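# Arbitrary spectral radii, growth rates and entropies of finitely generated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that quotients of a free group attain every value allowed by the trivial bounds for each of four invariants: the spectral radius, the Cheeger constant, the exponential growth rate and the Avez entropy. In particular, every number in $(0,1]$ is the spectral radius of a Cayley graph, and every number in $[1,2k-1]$ is the growth rate of a $k$-generated group. The quotients can be chosen residually finite. As in Pappas's construction of groups with arbitrary $p$-gradient, they are direct limits of quotients along which the invariant changes slowly.

## 1. Introduction

Let $\Gamma$ be a group with a finite generating set $S$ and a probability measure $\mu$. Every quotient $G$ of $\Gamma$ inherits both. We consider four invariants of $G$.

- For symmetric $\mu$, the **spectral radius** $\rho(G)$ is the norm of the Markov operator on $\ell^2(G)$.
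- For symmetric $\mu$, the **Cheeger constant** is $\iota(G)=\inf_A |A|^{-1}\sum_{x\in A}\mu\{s: xs\notin A\}$, where $A\subset G$ is finite and nonempty.
- The **growth rate** is $e^{v(G)}$, where $v(G)=\lim \frac1n\log|B_G(n)|$ and $B_G(n)$ is the ball in the word metric.
- For $\mu$ with finite first moment whose support generates $\Gamma$ as a semigroup, the **Avez entropy** is $h(G)=h(G,\mu)=\lim\frac1n \operatorname{Ent}(w_n)$. Here $w_n$ is the $\mu$-random walk on $G$, and $\operatorname{Ent}$ is Shannon entropy.

Each of $1-\rho,\ \iota,\ v,\ h$ is nonnegative and does not increase on passing to a quotient. We determine which values occur.

### Previous results

Kassabov and Pak [KP] proved that spectral radii and entropies of Cayley graphs take continuum many values. They also proved that the set of spectral radii in a fixed degree has no isolated points, except possibly its minimum. They state as open whether every number in $(0,1]$ is a spectral radius.

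Tamuz and Zheng [TZ] asked which entropies occur for quotients of a free group. They showed that this set has no isolated points, except possibly its maximum, and noted that it contains a Cantor set. Ron-George and Yadin [RY, Conjecture 1.3] conjectured that it is a full interval for virtually free groups. The full interval was known when normal subgroups are replaced by invariant random subgroups [Bow, RY].

Grigorchuk and de la Harpe [GH] showed that growth rates of groups with a fixed number of generators accumulate at $1$. Erschler [Ers] showed that there are continuum many growth rates.

For subgroups of a free group that are not required to be normal, every growth rate occurs [LWY, CLWY]. This concerns Schreier graphs rather than Cayley graphs. To my knowledge, the values of none of the four invariants on quotients of a free group were known even to be dense in the allowed interval.

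### New results

Throughout, $F=F(a,b)$ is the free group of rank two. Let $\mathcal C$ be the class of groups having a finite-index subgroup that embeds in a finite direct power of $F$. It contains all finitely generated virtually free groups.

**Theorem 1.** *Let $\Gamma\in\mathcal C$ be finitely generated, and let $\Phi$ be any one of $1-\rho,\ \iota,\ v,\ h$. For every $\alpha\in[0,\Phi(\Gamma)]$ there is a residually finite quotient $G$ of $\Gamma$ with $\Phi(G)=\alpha$. The kernel can be chosen to avoid any given finite subset of $\Gamma\setminus\{1\}$.*

**Corollary 2.** *Let $d\ge3$ and $k\ge 2$, and consider simple random walks.*

1. *The spectral radii of $d$-regular Cayley graphs form the interval $[2\sqrt{d-1}/d,\,1]$. Hence every number in $(0,1]$ is a spectral radius.*
2. *Their Cheeger constants form the interval $[0,(d-2)/d]$.*
3. *The growth rates of groups with $k$ marked generators form the interval $[1,2k-1]$.*
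4. *Their Avez entropies form the interval $[0,\frac{k-1}{k}\log(2k-1)]$.*

This follows by applying Theorem 1 to the free product of $d$ groups of order two and to the free group of rank $k$. Parts 1 and 4 answer the questions of Kassabov–Pak and Tamuz–Zheng. Theorem 1 also proves the Ron-George–Yadin conjecture for all generating measures with finite first moment. Some hypothesis on $\Gamma$ is needed, since a simple group has only two quotients.

### Method

Pappas [Pap] realizes every positive number as a $p$-gradient using two facts. A lower bound on the invariant survives direct limits, and one can pass to a proper quotient while losing arbitrarily little. We follow this scheme.

In our setting the second fact fails for general groups, so we make every finite stage stay in $\mathcal C$. The main work is to construct finite chains of quotients in $\mathcal C$ that cross the whole range of the invariant in small steps. This is done in Section 3 for $\rho$ and $\iota$, and in Sections 4 and 5 for $v$ and $h$.

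## 2. The limiting argument

The class $\mathcal C$ is closed under subgroups, finite direct products and finite-index overgroups. Its members are residually finite.

**Lemma 3.** *Theorem 1 holds for $\Phi$ provided that the following two properties hold.*

**(L)** *If $N_1\le N_2\le\cdots$ are normal in $\Gamma$, then $\Phi(\Gamma/\bigcup N_j)=\lim\Phi(\Gamma/N_j)$.*

**(D)** *Let $G\in\mathcal C$ be a quotient of $\Gamma$, let $U\lhd G$ have finite index, let $0\le\alpha<\Phi(G)$, and let $\delta>0$. Then $G$ has a quotient $G'\in\mathcal C$, with kernel contained in $U$, such that $\alpha<\Phi(G')\le\alpha+\delta$.*

*Proof.* If $\alpha=\Phi(\Gamma)$, take $G=\Gamma$. Otherwise enumerate $\Gamma=\{g_1,g_2,\dots\}$. Put $N_0=1$, and let $U_0$ be a finite-index normal subgroup avoiding the given finite set.

Inductively, (D) gives a normal subgroup $N_j$ with
$$N_{j-1}\le N_j\le U_{j-1},\qquad \Gamma/N_j\in\mathcal C,\qquad \alpha<\Phi(\Gamma/N_j)\le\alpha+1/j .$$
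By residual finiteness, choose a finite-index normal subgroup $U_j$ with $N_j\le U_j\le U_{j-1}$, such that $g_j\notin U_j$ if $g_j\notin N_j$.

Then $N=\bigcup N_j$ equals $\bigcap U_j$, so $\Gamma/N$ is residually finite. By (L), $\Phi(\Gamma/N)=\alpha$. ∎

**Wreath products.** Write $A\wr m=A^m\rtimes \operatorname{Sym}(m)$, with multiplication
$$(f,\pi)(f',\pi')=\big(i\mapsto f(i)f'(i\pi),\ \pi\pi'\big).$$
If $A$ has a word length, put $\|(f,\pi)\|=\sum_i|f(i)|$. This function is subadditive and invariant under inversion.

Let $G$ and $U$ be as in (D). Choose a finite-index normal subgroup $H\le U$ of $G$ that embeds in some $F^r$. The Kaloujnine–Krasner embedding $G\le H\wr[G:H]$ gives
$$G\le F\wr m,\qquad H=G\cap F^m\le U. \tag{1}$$
For $N\lhd F$, let $G_N$ be the image of $G$ in $(F/N)\wr m$. The kernel of $G\to G_N$ lies in $H$. If $F/N\in\mathcal C$, then $G_N\in\mathcal C$. We will always prove (D) with $G'=G_N$ for a suitable $N$.

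## 3. Spectral radius and Cheeger constant

### 3.1 Random sections

Let $G\to\bar G$ be a surjective homomorphism, and let $\sigma:\bar G\to G$ be a random set-theoretic section. The *defect* of $g\in G$ is
$$\operatorname{def}(g)=\sup_{x\in\bar G}\ \mathbb P[\sigma(xg)\ne\sigma(x)g].$$
Clearly $\operatorname{def}(gg')\le\operatorname{def}(g)+\operatorname{def}(g')$ and $\operatorname{def}(g^{-1})=\operatorname{def}(g)$.

Let $\mu$ be symmetric and $p\in\{1,2\}$. For a function $f$ on a quotient $G$ of $\Gamma$, put
$$\mathcal E_p(f)=\sum_{s\in\Gamma}\mu(s)\sum_{x\in G}|f(xs)-f(x)|^p .$$
Let $\Phi_p(G)$ be the infimum of $\mathcal E_p(f)$ over finitely supported $f\ge0$ with $\|f\|_p=1$. The variational principle gives $\Phi_2=2(1-\rho)$, and the coarea formula gives $\Phi_1=2\iota$. Both vanish on amenable groups.

**Lemma 4.** *The invariant $\Phi_p$ satisfies (L). For every random section of $G\to\bar G$,*
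$$\Phi_p(\bar G)\le\Phi_p(G)\le\Phi_p(\bar G)+2\sum_s\mu(s)\operatorname{def}(s).$$

*Proof.* Given a function on $G$, take its $\ell^p$-norm on each fibre. The resulting function on $\bar G$ has the same norm and, by the triangle inequality, no larger energy. This proves the first inequality.

Given $f\ge0$ on $\bar G$ and a section $\sigma$, define $f_\sigma(\sigma(x))=f(x)$, and let $f_\sigma$ vanish elsewhere. Then $\|f_\sigma\|_p=\|f\|_p$, and
$$\mathcal E_p(f_\sigma)\le\mathcal E_p(f)+\sum_s\mu(s)\sum_{x:\ \sigma(xs)\ne\sigma(x)s}\big(f(x)^p+f(xs)^p\big). \tag{2}$$
Taking expectations proves the second inequality.

For (L), fix a section $\Gamma/\bigcup N_j\to\Gamma$, and let $\sigma_j$ be its reduction modulo $N_j$. Each pair $(x,s)$ satisfies $\sigma_j(xs)=\sigma_j(x)s$ for large $j$. By dominated convergence, the error term in (2) tends to zero. Together with monotonicity this gives (L). ∎

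Call a surjection $F/N\to F/N'$ **$\varepsilon$-thin** if it has a random section with $\operatorname{def}(a),\operatorname{def}(b)\le\varepsilon$.

The Cayley graph of a quotient of $F$ has an edge $(x,s)$ from $x$ to $xs$ for every vertex $x$ and every $s\in\{a,b\}$. Paths may traverse edges in either direction.

**Lemma 5.** *Let $N\le N'$ be normal in $F$. Suppose there is a random set $Z$ of edges of the Cayley graph of $F/N'$ such that each edge lies in $Z$ with probability at most $\varepsilon$, and every closed path avoiding $Z$ has label in $N$. Then $F/N\to F/N'$ is $\varepsilon$-thin.*

*Proof.* Enumerate the vertices, and fix a lift of each to $F/N$. After deleting $Z$, lift the first vertex of each component and extend along paths in that component. By hypothesis the extension is well defined. The resulting section satisfies $\sigma(xs)=\sigma(x)s$ whenever $(x,s)\notin Z$. ∎

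### 3.2 A thin chain from a free group to a virtually abelian group

**Proposition 6.** *For every $\varepsilon\in(0,1)$ there are normal subgroups $1=N_0\le N_1\le\dots\le N_n$ of $F$ such that every $F/N_i$ lies in $\mathcal C$, every map $F/N_i\to F/N_{i+1}$ is $\varepsilon$-thin, and $F/N_n$ is virtually abelian.*

*Proof.* Choose integers $\ell$ and $R$ with $(1-\varepsilon/2)^\ell\le\varepsilon/2$ and $R\ge1/\varepsilon$. Put $J=2\cdot5^\ell$.

**A finite graph with walls.** We use the walls of a mod 2 homology cover, as in [AGŠ]. Let $Y_0$ be the Cayley graph of a finite quotient of $F$, with girth greater than $2RJ$. Consider the words whose path in $Y_0$ is closed and crosses every edge an even number of times. They form a finite-index normal subgroup $K$ of $F$. Let $Q=F/K$, and let $Y$ be its Cayley graph, with edge set $E$. The group $Q$ acts freely on $E$. Since $Y$ covers $Y_0$, its girth exceeds $2RJ$.

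For $y,y'\in Q$, project a path from $y$ to $y'$ to $Y_0$. Let $W(y,y')$ be the set of edges that the projection crosses an odd number of times. This set does not depend on the path. We claim that
$$d_Y(y,y')\ge\ell\quad\Longrightarrow\quad |W(y,y')|\ge\ell. \tag{3}$$
Indeed, if $|W(y,y')|<\ell$, then $W(y,y')$ contains no cycle. Its mod 2 boundary is the sum of the images of $y$ and $y'$, so it is a simple path between those images, possibly empty. By the definition of $K$, its lift at $y$ ends at $y'$. Thus $d_Y(y,y')<\ell$.

**The subgroups.** For $q\in Q$ and $w\in F$, the path from $q$ labelled $w$ spells an element of the free group on $E$. For $T\subset E$, delete all letters outside $T$, and call the result $c_T(q,w)\in F(T)$. Then
$$c_T(q,ww')=c_T(q,w)\,c_T(qw,w').$$
For a $Q$-invariant family $\mathcal K$ of subsets of $E$, put
$$N_{\mathcal K}=\{w\in K:\ c_T(q,w)=1\text{ for all }T\in\mathcal K,\ q\in Q\}.$$
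By invariance, it suffices to check the condition for a single $q$. The cocycle identity shows that $N_{\mathcal K}$ is normal in $F$. The group $K/N_{\mathcal K}$ embeds in $\prod_{T\in\mathcal K}F(T)$, so $F/N_{\mathcal K}\in\mathcal C$.

Let $\mathcal K_1$ consist of the sets of edges whose initial vertices are pairwise at distance at least $\ell$. Obtain $\mathcal K_{i+1}$ from $\mathcal K_i$ by removing the $Q$-orbit of one member of largest cardinality. Stop at the first family $\mathcal K_n$ whose members all have at most one element. Every $\mathcal K_i$ is closed under taking subsets.

Put $N_i=N_{\mathcal K_i}$ for $i\ge1$. These subgroups increase, and $K/N_n$ is abelian. It remains to prove thinness.

**The first step is thin.** For each edge, fewer than $J$ other edges have initial vertex at distance less than $\ell$ from its own. Greedy colouring therefore partitions $E$ into colour classes $T_1,\dots,T_J\in\mathcal K_1$. The maps
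$$\varphi_j:F/N_1\to F(T_j),\qquad \varphi_j(wN_1)=c_{T_j}(1,w),$$
are well defined. Pull the colouring back to the Cayley graph of $F/N_1$. Crossing an edge of colour $j$ moves $\varphi_j$ along one edge of the Cayley tree of $F(T_j)$, and leaves the other coordinates unchanged.

Choose $t$ uniformly in $\mathbb Z/R$. Put an edge $(x,s)$ of colour $j$ in $Z$ if
$$\max\big(|\varphi_j(x)|,|\varphi_j(xs)|\big)\equiv t\pmod R .$$
This has probability $1/R\le\varepsilon$. The corresponding cuts divide each Cayley tree into pieces of diameter less than $2R$. Along a path avoiding $Z$, each $\varphi_j$ stays in one piece.

A non-backtracking path of length $2RJ$ projects to a path in $Y$ with distinct edges. Some colour $j$ occurs on it at least $2R$ times. Then $\varphi_j$ is multiplied by a word in at least $2R$ distinct letters, so it moves a distance at least $2R$. Hence the path meets $Z$.

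It follows that the complement of $Z$ is a forest. Every closed path in it has trivial label in $F$, and Lemma 5 applies.

**The later steps are thin.** Suppose $\mathcal K_{i+1}$ is obtained by removing the orbit of $T$. Fix distinct edges $e,e'\in T$, with initial vertices $y,y'$. Select each edge of $Y_0$ independently with probability $\varepsilon/2$, and let $Z_0\subset E$ be the preimage of the selected set.

If $qy$ and $qy'$ are connected in $Y\setminus Z_0$, then no edge of $W(qy,qy')$ was selected. By (3), this has probability at most $\varepsilon/2$. Put
$$Z_1=Z_0\cup\{qe:\ qy\text{ and }qy'\text{ are connected in }Y\setminus Z_0\}.$$
Since $Q$ acts freely on $E$, each edge lies in $Z_1$ with probability at most $\varepsilon$. For every $q$, no path avoiding $Z_1$ uses both $qe$ and $qe'$.

Let $Z$ be the preimage of $Z_1$ in the Cayley graph of $F/N_{i+1}$. Consider a closed path avoiding $Z$, starting above $q_0\in Q$, with label $w\in N_{i+1}$. For each $q$, its projection to $Y$ misses some edge $f\in qT$. Since $qT\setminus\{f\}\in\mathcal K_{i+1}$, we have
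$$c_{qT}(q_0,w)=c_{qT\setminus\{f\}}(q_0,w)=1 .$$
Thus $w\in N_i$, and Lemma 5 applies. ∎

### 3.3 Proof of (D) for $\Phi_p$

Embed $G$ as in (1), and take the chain of Proposition 6. Apply the random section of $F/N_i\to F/N_{i+1}$ in each coordinate. This gives a random section of
$$(F/N_i)\wr m\to(F/N_{i+1})\wr m$$
for which the image of $g\in F\wr m$ has defect at most $\varepsilon\|g\|$.

Let $P$ be the kernel of this map. The section sends $G_{N_{i+1}}$ into $PG_{N_i}$. Choose representatives $z\in P$ for the left cosets of $G_{N_i}$ in $PG_{N_i}$, and compose the section with the map $zg\mapsto g$. This map preserves fibres and commutes with right multiplication by $G_{N_i}$. We obtain a random section of $G_{N_i}\to G_{N_{i+1}}$ with the same bound on defects. By Lemma 4,
$$\Phi_p(G_{N_i})-\Phi_p(G_{N_{i+1}})\le2\sum_s\mu(s)\min(1,\varepsilon\|s\|).$$

For small $\varepsilon$, the right side is at most $\delta$. The chain starts at $G$, where $\Phi_p>\alpha$, and ends at a virtually abelian group, where $\Phi_p=0$. Its last member with $\Phi_p>\alpha$ satisfies (D). This proves Theorem 1 for $1-\rho$ and $\iota$. ∎

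## 4. Quotients of small growth together carry all the entropy

Following [KP, TZ], we will take diagonal products of quotients. Tamuz and Zheng used factors of small entropy to produce small positive increments. The new point is Proposition 8, which shows that such increments can add up to the full entropy.

We use the following known results. On a finitely generated group, a measure with finite first moment has finite entropy. We write $I$ for mutual information.

**(F1)** For a random walk $(w_n)$ whose step law $\theta$ has finite entropy, $h=I(w_1;\mathcal T)$, where $\mathcal T$ is the tail $\sigma$-algebra. The tail is trivial if $h=0$ [KV]. We also use the standard inequality $h\le v\sum_s\theta(s)|s|$.

**(F2)** Let $\theta$ be a probability measure on $F$ with finite first moment whose support generates a non-cyclic subgroup. Then $w_n$ converges almost surely to a point $\xi\in\partial F$ with non-atomic law. This point generates the Poisson boundary, so $h(F,\theta)=I(w_1;\xi)$ [Kai, §§2, 7].

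**(F3)** On a group that is virtually $\mathbb Z^d$ with $d\ge3$, every random walk whose support generates the group is transient [Woe, §3].

**(F4)** Let $\mu$ have finite entropy and generate $G$ as a semigroup. Let $H\le G$ have finite index, and let $\theta$ be the law of the walk at its first return to $H$. Then $h(H,\theta)=[G:H]\,h(G,\mu)$ [HLT].

**(F5)** There are non-amenable groups $\Lambda=\langle\lambda_1,\dots,\lambda_4\rangle\in\mathcal C$ with $v(\Lambda)$ arbitrarily small. Indeed, the first Grigorchuk group has $v=0$ and is a marked limit of four-generated groups that are virtually direct products of non-abelian free groups ([GH]; see also [BGH, §1]). The function $v=\inf_n\frac1n\log|B(n)|$ is upper semicontinuous.

**Lemma 7.** *Let $A$ be finitely generated, and let $W\le A\wr m$ have a finite generating set whose elements satisfy $\|s\|\le C$. Then $v(W)\le Cv(A)$.*

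*Proof.* Given $\eta>0$, choose $c$ with $|B_A(r)|\le ce^{(v(A)+\eta)r}$ for all $r$. Elements of $B_W(n)$ satisfy $\|g\|\le Cn$. Summing over the possible lengths of their coordinates gives
$$|B_W(n)|\le m!\,(Cn+1)^mc^me^{(v(A)+\eta)Cn}.$$
Let $n\to\infty$ and then $\eta\to0$. ∎

Fix $\varepsilon>0$. Let $\mathcal N_\varepsilon$ be the set of $N\lhd F$ such that $F/N\in\mathcal C$ and $v(F/N)\le\varepsilon$ with respect to $a,b$. Each such $N$ is the kernel of a homomorphism to some $F\wr m$, so this set is countable. List it as $N_1,N_2,\dots$, and put
$$M_0=F,\qquad M_k=N_1\cap\dots\cap N_k .$$

**Proposition 8.** *For every probability measure $\theta$ on $F$ with finite first moment,*
$$\lim_{k\to\infty}h(F/M_k,\theta)=h(F,\theta).$$

*Proof.* Let $L$ be the subgroup generated by the support of $\theta$. If $L$ is cyclic, all these entropies vanish. Assume that it is not, and let $w_n\to\xi$ as in (F2).

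Let $\mathcal T_k$ be the tail $\sigma$-algebra of $(w_nM_k)_n$. These $\sigma$-algebras increase with $k$. Let $\mathcal T_\infty$ be their join, completed by null sets.

It suffices to show that $\xi$ is $\mathcal T_\infty$-measurable. Indeed, conditionally on $w_1M_k$, the step $w_1$ is independent of the quotient walk. So (F1), (F2) and martingale convergence then give
$$h(F,\theta)=I(w_1;\xi)\le I(w_1;\mathcal T_\infty)=\lim_k I(w_1;\mathcal T_k)=\lim_k h(F/M_k,\theta).$$
The reverse inequality is monotonicity.

**Step 0: a closed space of harmonic functions.** Let $V$ be the vector space of bounded $\theta$-harmonic functions $u$ on $L$ such that $\lim_n u(gw_n)$ is $\mathcal T_\infty$-measurable for every $g\in L$. It is invariant under left translation by $L$. It contains every bounded harmonic function that factors through $F/N$ for some $N\in\mathcal N_\varepsilon$.

The space $V$ is closed under uniformly bounded pointwise limits $u_j\to u$. To see this, fix $g$, and let $X_j$ and $X$ be the corresponding martingale limits. For each $n$,
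$$\mathbb E[X_j\mid w_1,\dots,w_n]=u_j(gw_n)\longrightarrow u(gw_n)=\mathbb E[X\mid w_1,\dots,w_n].$$
Thus $X_j\to X$ weakly in $L^2$, and the subspace $L^2(\mathcal T_\infty)$ is weakly closed.

Fix an edge $e$ of the Cayley tree of $F$, oriented away from $1$, and put
$$u_e(g)=\mathbb P[\text{the ray from $1$ to $g\xi$ contains }e].$$
The limit of $u_e(w_n)$ is the indicator that the ray to $\xi$ contains $e$. As $e$ varies, these indicators determine $\xi$. So it suffices to prove that $u_e\in V$.

Take $\Lambda$ from (F5) with $v(\Lambda)\le\varepsilon/4$. Being non-amenable, it acts on a compact metrizable space $\Omega$ with no invariant probability measure. Give $\operatorname{Prob}(\Omega)$ its compact weak-$*$ topology.

Call a map $\Psi:L\to\operatorname{Prob}(\Omega)$ *good* if $g\mapsto\int f\,d\Psi(g)$ lies in $V$ for every $f\in C(\Omega)$. Goodness is preserved by pointwise limits of sequences, by left translation of the argument, and by applying a fixed element of $\Lambda$ to all values.

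Fix $x\in L\setminus\{1\}$. In Steps 1–3 we also fix an integer $t\ge1$, and put $e_i=x^{it}e$ for $1\le i\le4$. If $K\lhd F$ contains none of $x^t,x^{2t},x^{3t}$, then the edge orbits $Ke_i$ are distinct. Label the oriented edges in $Ke_i$ by $\lambda_i$, their reverses by $\lambda_i^{-1}$, and all other edges by $1$. Let $c_K(g)\in\Lambda$ be the product of the labels along any path from $1$ to $g$ in the tree.

**Step 1: $K$ of finite index.** The element $\beta(gK,s)=c_K(g)^{-1}c_K(gs)$ depends only on $gK$ and $s\in F$. This cocycle defines a homomorphism
$$F\to\Lambda\wr[F:K],\qquad s\mapsto\big((\beta(y,s))_{y\in F/K},\ y\mapsto ys\big).$$
Only four edge orbits are labelled, so the images of $a$ and $b$ have $\|\cdot\|\le4$. By Lemma 7, the kernel $N$ of this homomorphism belongs to $\mathcal N_\varepsilon$.

By the Markov–Kakutani fixed point theorem, there is $\psi:F/K\to\operatorname{Prob}(\Omega)$ with
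$$\psi(y)=\sum_s\theta(s)\,\beta(y,s)\,\psi(ys).$$
The map $g\mapsto c_K(g)\psi(gK)$ is harmonic and depends only on $gN$. Its restriction to $L$ is therefore good.

**Step 2: virtually abelian $F/K$.** By M. Hall's theorem, a rank-three free subgroup of $L$ is a free factor of a finite-index subgroup $H_0\le F$. Choose finite-index normal subgroups $H_1\ge H_2\ge\cdots$ of $F$ with trivial intersection, such that $H_1\le H_0$ and $x^t,x^{2t},x^{3t}\notin H_1$.

Put $K_j=[H_j,H_j]$. Each $F/K_j$ is virtually abelian. There is a homomorphism $H_0\to\mathbb Z^3$ that is onto on our rank-three subgroup, and it kills $K_1$. So the image of $L$ in $F/K_1$ is virtually $\mathbb Z^d$ with $d\ge3$. By (F3), the walk $w_nK_1$ is transient.

Since $H_j/K_j$ is free abelian, $K_j$ is the intersection of a decreasing sequence of finite-index normal subgroups $K\le H_j$ of $F$. Along this sequence $c_K\to c_{K_j}$ pointwise. Apply Step 1, and pass to a subsequence along which the maps $g\mapsto\psi(gK)$ converge pointwise. We obtain a good map
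$$\Psi_j(g)=c_{K_j}(g)\,\psi_j(gK_j).$$

**Step 3: only four labelled edges.** For $g\in L$, join $1,g,gw_1,gw_2,\dots$ successively by geodesics. Almost surely this path crosses $K_1e_1\cup\dots\cup K_1e_4$ only finitely many times. Indeed, a given letter of a step $s$ crosses this set for at most four starting cosets in $F/K_1$. By transience, the expected number of visits to any coset is bounded by a constant $c$. So the expected number of crossings after $g$ is at most $4c\sum_s\theta(s)|s|<\infty$.

This has two consequences.

- For each $j$, the sequence $c_{K_j}(gw_n)$ is eventually equal to a random element $\gamma_j(g)\in\Lambda$.
- Since $\bigcap K_j=1$, almost surely $\gamma_j(g)=\gamma(g)$ for all large $j$. Here $\gamma(g)$ is the product of the labels along the ray from $1$ to $g\xi$ when only $e_1,\dots,e_4$ are labelled.

The martingale $\Psi_j(gw_n)$ converges almost surely, so $\psi_j(gw_nK_j)$ converges too. The walk on the virtually abelian group $F/K_j$ has trivial tail by (F1). The latter limit is therefore a deterministic measure $\nu_j(g)$. Conditioning on the first step gives $\nu_j(gs)=\nu_j(g)$ for $s\in\operatorname{supp}\theta$. Hence $\nu_j(g)=\nu_j$ does not depend on $g\in L$, and
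$$\Psi_j(g)=\mathbb E[\gamma_j(g)\nu_j].$$
Let $\nu^{(t)}$ be a subsequential limit of $(\nu_j)$. By bounded convergence, the map
$$\Psi^{(t)}(g)=\mathbb E[\gamma(g)\nu^{(t)}]$$
is good.

**Step 4: separating the four edges.** For each $i$, the map
$$g\mapsto c_{\{1\}}(x^{it})^{-1}\,\Psi^{(t)}(x^{it}g)=\mathbb E[\gamma^{i,t}(g)\nu^{(t)}]$$
is good. Here $\gamma^{i,t}(g)$ is the product of the labels along the ray from $1$ to $g\xi$ when $x^{(l-i)t}e$ is labelled $\lambda_l$, for $1\le l\le4$.

As $t\to\infty$, the edges with $l\ne i$ tend to the endpoints of the axis of $x$. Almost surely $g\xi$ is neither endpoint, since its law is non-atomic. So for large $t$, the element $\gamma^{i,t}(g)$ equals $\lambda_i$ if the ray contains $e$, and equals $1$ otherwise.

Let $\nu$ be a subsequential limit of $(\nu^{(t)})$. It does not depend on $i$. We conclude that each of the four maps
$$g\mapsto\nu+u_e(g)(\lambda_i\nu-\nu)$$
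is good. Since $\nu$ is not $\Lambda$-invariant, $\lambda_i\nu\neq\nu$ for some $i$. Integrating a continuous function that distinguishes these two measures gives $u_e\in V$. ∎

## 5. Growth and entropy

### 5.1 Property (L)

Let $K_1\le K_2\le\cdots$ be normal in $\Gamma$, with union $K$. By subadditivity,
$$v=\inf_n\tfrac1n\log|B(n)|,\qquad h=\inf_n\tfrac1n\operatorname{Ent}(w_n).$$
For fixed $n$, the sizes $|B_{\Gamma/K_j}(n)|$ decrease and eventually equal $|B_{\Gamma/K}(n)|$.

Likewise, $\operatorname{Ent}(w_nK_j)$ decreases to $\operatorname{Ent}(w_nK)$. To check this, let $A\subset\Gamma$ be finite. Let $X_A$ equal $w_n$ if $w_n\notin A$, and a dummy symbol otherwise. For large $j$, the pair $(w_nK,X_A)$ determines $w_nK_j$. Moreover $\operatorname{Ent}(X_A)\to0$ as $A$ exhausts $\Gamma$, because $\operatorname{Ent}(w_n)<\infty$.

Interchanging the infima over $n$ and $j$ proves (L) for both invariants.

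### 5.2 Recovering growth from entropy

We need a free subsemigroup of nearly full growth. The first part of the proof is a tree version of a lemma of Abels, Margulis and Soifer [AMS].

**Lemma 9.** *Let $G\le F\wr m$ be finitely generated, and let $H=G\cap F^m$. There is a constant $C_0$ such that for every $n\ge1$ there is a set $A\subset H\cap B_G(n+C_0)$ with*
$$|A|\ge\frac{|B_G(n)|}{C_0n^m}\qquad\text{and}\qquad|A^l|=|A|^l\quad\text{for all }l\ge1 .$$

*Proof.* Let $p_i:H\to F$ be the coordinate maps. Write each $x\in F$ as a reduced product $uwu^{-1}$ with $w$ cyclically reduced, and put $\kappa(x)=|u|$. This is the length of the longest common prefix of $x$ and $x^{-1}$.

We claim that there are a finite set $D\subset H$ and a constant $c$ such that, for every $y\in H$, some $d\in D$ satisfies $\kappa(p_i(yd))\le c$ for all $i$.

Otherwise there is a sequence $(y_j)$ in $H$ with $\max_i\kappa(p_i(y_jd))\to\infty$ for every $d\in H$. Pass to a subsequence so that $p_i(y_j)^{\pm1}\to\xi_i^\pm\in F\cup\partial F$ for every $i$. If $\xi_i^+\in F$, or if $p_i(H)$ is cyclic, then $\kappa(p_i(y_jd))$ is bounded for every $d$.

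For each remaining $i$, it is bounded unless $p_i(d)\xi_i^+=\xi_i^-$. Stabilizers of boundary points in $F$ are cyclic. So the solutions $d$ of this equation, if any, form a coset of an infinite-index subgroup of $H$. By B. H. Neumann's lemma, finitely many such cosets cannot cover $H$. An element $d$ outside them gives a contradiction, which proves the claim.

Multiply each element of $B_G(n)$ by a coset representative to bring it into $H$, and then by a suitable $d\in D$. This map has fibres of bounded size and increases lengths by a bounded amount. For each element $y$ of its image, $p_i(y)=u_iw_i(y)u_i^{-1}$ with $|u_i|\le c$ and $|w_i(y)|=O(n)$.

Partition the image according to the words $u_i$, the lengths $|w_i(y)|$, and the first and last letters of the nonempty words $w_i(y)$. There are $O(n^m)$ classes. Let $A$ be a largest one. For $y_1,\dots,y_l\in A$,
$$u_i^{-1}\,p_i(y_1\cdots y_l)\,u_i=w_i(y_1)\cdots w_i(y_l).$$
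There is no cancellation on the right, and all its factors have the same length. So the product $y_1\cdots y_l$ determines every coordinate of every factor. ∎

### 5.3 Proof of (D) for $v$ and $h$

Let $\Phi$ be $v$ or $h$. Embed $G$ as in (1), and let $C=\max_{s\in S}\|s\|$. For $\varepsilon>0$, take $N_k$ and $M_k$ as in Section 4. Put $G_k=G_{M_k}\in\mathcal C$, and let $H_k$ be the image of $H$ in $G_k$.

**The steps are small.** The group $G_0$ is finite, so $\Phi(G_0)=0$. Lemma 7 gives $v(G_{N_k})\le C\varepsilon$, and (F1) then gives $h(G_{N_k})\le C\varepsilon\sum_s\mu(s)|s|$. The group $G_k$ embeds diagonally in $G_{k-1}\times G_{N_k}$. Hence, if $\varepsilon$ is small enough,
$$\Phi(G_k)\le\Phi(G_{k-1})+\Phi(G_{N_k})\le\Phi(G_{k-1})+\delta\qquad\text{for all }k\ge1 .$$

It remains to prove that $\Phi(G_k)\to\Phi(G)$. The first $G_k$ with $\Phi(G_k)>\alpha$ will then satisfy (D).

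**Measures on $H$.** Let $\theta$ be a probability measure on $H$ with finite first moment in $G$. Its coordinate images $\theta_i=(p_i)_*\theta$ have finite first moment on $F$. Let $w_n$ be the $\theta$-walk, with image $\bar w_n\in H_k$. Subadditivity of conditional entropy gives
$$\operatorname{Ent}(w_n\mid\bar w_n)\le\sum_{i=1}^m\operatorname{Ent}\big(p_i(w_n)\mid p_i(w_n)M_k\big).$$
Divide by $n$ and let $n\to\infty$. By Proposition 8,
$$0\le h(H,\theta)-h(H_k,\theta)\le\sum_{i=1}^m\big(h(F,\theta_i)-h(F/M_k,\theta_i)\big)\xrightarrow[k\to\infty]{}0. \tag{4}$$

**Entropy.** Let $\theta$ be the first-return law of the $\mu$-walk to $H$. The return time has finite mean, so $\theta$ has finite first moment by Wald's identity. The kernel of $G\to G_k$ lies in $H$. Therefore $[G_k:H_k]=[G:H]$, and the first-return law to $H_k$ is the image of $\theta$. By (F4) and (4),
$$h(G_k,\mu)=\frac{h(H_k,\theta)}{[G:H]}\longrightarrow\frac{h(H,\theta)}{[G:H]}=h(G,\mu).$$

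**Growth.** Fix $n$, and let $\theta$ be uniform on the set $A$ of Lemma 9. Then $h(H,\theta)=\log|A|$. After $l$ steps, the image of this walk lies in $B_{G_k}(l(n+C_0))$. Hence $h(H_k,\theta)\le(n+C_0)v(G_k)$, and (4) gives
$$\liminf_k v(G_k)\ge\frac{\log|B_G(n)|-\log(C_0n^m)}{n+C_0}.$$
The right side tends to $v(G)$ as $n\to\infty$. Since $v(G_k)\le v(G)$, we get $v(G_k)\to v(G)$.

Thus (L) and (D) hold for $v$ and $h$. By Lemma 3, the proof of Theorem 1 is complete. ∎
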